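\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[Multiplicative inequalities]{Multiplicative inequalities for Euler characteristics of irregular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The fibrations of a compact K\"ahler $n$-fold of maximal Albanese
dimension determine rational numbers $g_1\geq\dots\geq g_n\geq 1$
whose sum is its irregularity $q$. We prove that the geometric genus
is at least $\prod g_i$, and that the Euler characteristic of the
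canonical bundle is at least $\prod(g_i-1)$ if $g_n\geq 8n/7$. For
$g_n>1$, equality characterizes products of curves up to
bimeromorphic equivalence. In the absence of higher irrational
pencils, this replaces the known bounds, which are linear in $q$, by
bounds of the optimal order $q^n$. Bounds of the same order follow
for intersection homology Euler characteristics of arbitrarily
singular subvarieties of simple abelian varieties.
\end{abstract}

\maketitle

\section{Introduction}

We give lower bounds for the genera and Euler characteristics of a
variety in terms of the morphisms which it admits. The formulae of
Cappell, Maxim and Shaneson \cite{CMS} express the (intersection
homology) Euler characteristic of the source of a proper morphism as
a product, plus corrections coming from the singular strata. These
corrections have no definite sign. We show that a variety which is
generically finite over its image in a complex torus has a canonical
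product term which bounds its genera from below, even when it has no
fibration to account for such a product.

Let $X$ be a compact K\"ahler $n$-fold of maximal Albanese dimension,
with irregularity $q$ and geometric genus $p_g$. Its \emph{slopes}
$g_1\geq\dots\geq g_n\geq1$ are characterized by
$$\sum_i\max(g_i-c,0)=\max_Y\,\bigl(q(Y)-c\dim Y\bigr),\qquad c\geq1,$$
where $Y$ runs over the smooth projective bases of meromorphic
fibrations of $X$. The slopes add up to $q$, and for a product of
curves they are the genera of the factors. We prove that
\begin{equation}\label{i1}
p_g(X)\geq g_1\cdots g_n,
\end{equation}
together with the corresponding sharp bound for every $h^{k,0}(X)$,
and that
\begin{equation}\label{i2}
\chi(\omega_X)\geq(g_1-1)\cdots(g_n-1)\qquad\text{if } g_n\geq 8n/7.
\end{equation}
For $g_n>1$, equality holds exactly when $X$ is bimeromorphic to a
product of curves (Theorems \ref{main} and \ref{equality}, Corollary
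\ref{chi}). We then pass to singular varieties. For instance, an
irreducible $n$-dimensional subvariety $Z$ of a simple abelian
variety of dimension $q\geq 8n^2/7$ satisfies
\begin{equation}\label{i3}
(-1)^nI\chi(Z)\geq 2\,(q/n-1)^n.
\end{equation}
We end with a short independent complement: for a submanifold of a
torus, or a K\"ahler manifold of nonpositive curvature, a nonzero
Euler characteristic bounds the canonical volume, and so leaves only
finitely many deformation types.

Earlier work concentrates on varieties without higher irrational
pencils, for which all slopes equal $q/n$. For surfaces there is the
Castelnuovo--de Franchis inequality $p_g\geq2q-3$, recently shown to
be strict for $q\geq6$ by Du and Ling \cite{DL}. Catanese \cite{Ca}
proved that $h^{k,0}\geq k(q-k)+1$. In the absence of irregular
fibrations, Pareschi and Popa \cite{PP} proved that
$\chi(\omega_X)\geq q-n$, and Lazarsfeld and Popa \cite{LP} found
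further inequalities, such as a bound for $p_g$ asymptotic to $4q$
on threefolds; see also \cite{GA}. For fixed $n$ these bounds are
linear in $q$. Ours are $p_g\geq(q/n)^n$ and, for large $q$,
$\chi(\omega_X)\geq(q/n-1)^n$. Symmetric products of curves show that
the exponent is optimal. Numerical characterizations of products
involving curves of genus two are due to Beauville \cite{Be} and to
Hacon and Pardini \cite{HP}. The nonnegativity of the left side of
(\ref{i3}) is due to Franecki and Kapranov \cite{FK}; see \cite{EGM}
for a topological proof, and \cite[\S2]{JKLM} for estimates in the
smooth case.

Our method is to estimate Bergman functions pointwise, in a metric
induced by a suitable flat metric on the Albanese torus. The flat
metric is found by a minimization of Kempf--Ness type \cite{KN}, as
for balanced metrics \cite{Do}. The combination of such a scaling
with log-concavity is analogous to the lower bound for the number of
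bases of a matroid in \cite{AOV}. The negative terms of
$\chi(\omega_X)$ are controlled by Yau's theorem, following
Popovici's proof \cite{Po} of the reverse Khovanskii--Teissier
inequality (cf. \cite{LX}). We do not know whether the hypothesis in
(\ref{i2}) can be dropped, or whether the factor $2$ in (\ref{i3})
can be replaced by $2^n$.

Manifolds are connected and $n\geq1$. We identify $H^{k,0}(X)$ with
the space of holomorphic $k$-forms, and write $\sigma_k$ for the
$k$-th elementary symmetric polynomial.

\section{Slopes and fibrations}

Let $X$ be a compact K\"ahler $n$-fold. For a subspace $W\subset
H^{1,0}(X)$, let $W(x)\subset T^*_xX$ be its space of values at $x$,
and let the \emph{rank} $r(W)$ be the generic dimension of $W(x)$.
Clearly
\begin{equation}\label{sub}
r(W+W')+r(W\cap W')\leq r(W)+r(W').
\end{equation}
Fix a subspace $V$ of rank $n$, and set $q=\dim V$. The main example
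is $V=a^*H^{1,0}(A)$, for a map $a:X\to A$ to a complex torus which
is generically finite onto its image.

We define $0=V_0\subset V_1\subset\dots\subset V_s=V$ inductively, in
the manner of Harder and Narasimhan. Let $\gamma_j$ be the maximum of
$$\frac{\dim W-\dim V_{j-1}}{r(W)-r(V_{j-1})},\qquad
V_{j-1}\subsetneq W\subset V,$$
and let $V_j$ be a maximizer of least dimension. Any larger subspace
has larger rank than $V_j$, so the denominators at the next step are
again positive. We have $\gamma_1\geq\dots\geq\gamma_s\geq1$, and
\begin{equation}\label{stable}
\dim W/V_{j-1}<\gamma_j\bigl(r(W)-r(V_{j-1})\bigr)\quad\text{for }
V_{j-1}\subsetneq W\subsetneq V_j.
\end{equation}
Put $n_j=r(V_j)-r(V_{j-1})$. The \emph{slopes} $g=(g_1\geq\dots\geq
g_n)$ of $V$ are the numbers $\gamma_j$, each repeated $n_j$ times.
Their sum is $q$. They do not depend on the choices made, because of
the following

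\begin{prop}\label{polygon} For every $c\geq0$,
\begin{equation}\label{max}
\max_{W\subset V}\bigl(\dim W-c\,r(W)\bigr)=\sum_i\max(g_i-c,0).
\end{equation}
\end{prop}

\begin{proof}
Given $W$, let $E_j=(W\cap V_j)+V_{j-1}$ and
$r_j=r(E_j)-r(V_{j-1})\leq n_j$. Then $\dim W=\sum\dim
E_j/V_{j-1}\leq\sum\gamma_jr_j$, while $\sum r_j\leq r(W)$ by
(\ref{sub}). This proves one inequality. Equality is attained by one
of the $V_j$.
\end{proof}

The link with morphisms is a form of the generalized
Castelnuovo--de Franchis theorem of Ran \cite{Ra} and Catanese
\cite{Ca}. We include a proof of the version needed. A
\emph{fibration} is a surjective holomorphic map with connected
fibers, where the base or the fiber is allowed to be a point.

\begin{lem}\label{cdf}
Let $M$ be a compact K\"ahler manifold and $W\subset H^{1,0}(M)$.
After blowing up $M$, there is a fibration $f:M\to Y$ onto a
projective manifold, with general fiber $F$, such that
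$$\dim W|_F\leq r(W)-\dim Y.$$
The kernel of $H^{1,0}(M)\to H^{1,0}(F)$ is $f^*H^{1,0}(Y)$.
\end{lem}

\begin{proof}
Choose $\alpha_1,\dots,\alpha_r\in W$ generically independent, with
$r=r(W)$. The meromorphic functions $u$ with
$du\wedge\alpha_1\wedge\dots\wedge\alpha_r=0$ form a field which is
algebraically closed in $\C(M)$. After blowing up, it is therefore
the function field of the base of a fibration $f:M\to Y$. If a
meromorphic form $\sum u_i\alpha_i$ is closed, then $\sum
du_i\wedge\alpha_i=0$, so all $u_i$ lie in $\C(Y)$. Applied to the
elements of $W$, this shows that the $\alpha_i|_F$ span $W|_F$ over
$\C$. Applied to the differentials of a transcendence basis of
$\C(Y)$, it gives $\dim Y$ independent linear relations among them.
For the last assertion, note that the map from $M$ to the quotient of
${\rm Alb}(M)$ by the image of ${\rm Alb}(F)$ factors through $Y$.
\end{proof}

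\begin{cor}\label{geom}
If $V=H^{1,0}(X)$ and $c\geq1$, then (\ref{max}) equals the maximum
of $q(Y)-c\dim Y$ over the fibrations of blow-ups of $X$ onto
projective manifolds $Y$. Hence all slopes equal $q/n$ if and only if
$q(Y)\leq(q/n)\dim Y$ for all such $Y$.
\end{cor}

\begin{proof}
For one inequality take $W=f^*H^{1,0}(Y)$. For the other, Lemma
\ref{cdf} gives for each $W$ a base $Y$ with $\dim Y\leq r(W)$ and
$\dim W\leq q(Y)+r(W)-\dim Y$. For the last assertion take $c=q/n$.
\end{proof}

In particular, the slopes are all equal if $X$ has no higher
irrational pencil, since then $q(Y)\leq\dim Y$ whenever $\dim Y<n$.
They are also all equal if $V=a^*H^{1,0}(A)$ with $A$ simple. Indeed,
if $r(W)<n$, then the fiber $F$ in Lemma \ref{cdf} has positive
dimension and generates $A$, so that $\dim W=\dim W|_F\leq r(W)$.

\section{Holomorphic Euler characteristic}

We keep the pair $(X,V)$. We will use the mixed Hodge index theorem
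(\cite{Gr,DN}) in the following form, obtained from the case of
K\"ahler classes by continuity. If $\Psi$ is a product of $n-2$ closed
semipositive $(1,1)$-forms, then $B(a,b)=\int_X ab\,\Psi$ has at most
one positive eigenvalue on $H^{1,1}(X;\R)$. Thus, if $B(h,h)>0$, then
\begin{gather}
B(a,h)^2\geq B(a,a)B(h,h),\label{af}\\
B(a,h)=B(a,a)=0\ \Longrightarrow\ B(a,\cdot)=0.\label{rad}
\end{gather}

A hermitian inner product on $V$, with orthonormal basis
$\alpha_1,\dots,\alpha_q$, defines the closed form
$\theta=\sum i\alpha_a\wedge\bar\alpha_a$. It is a K\"ahler form on
the Zariski open set $U=\{x: V(x)=T^*_xX\}$. Let
$\mu=\theta^n/\int\theta^n$. We normalize pointwise norms so that the
exterior products of a coframe $\xi$ with $\theta=\sum
i\xi_a\wedge\bar\xi_a$ are orthonormal. For $\beta\in H^{k,0}(X)$ put
\begin{equation}\label{norm}
\|\beta\|^2=\int_U|\beta(x)|^2\,d\mu=\frac{n!}{(n-k)!}\cdot
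\frac{\int i^{k^2}\beta\wedge\bar\beta\wedge\theta^{n-k}}{\int\theta^n}.
\end{equation}

\begin{lem}\label{yau}
If $\beta\in H^{k,0}(X)$ and $\beta'\in H^{n-k,0}(X)$, then
$\|\beta\wedge\beta'\|\leq\|\beta\|\,\|\beta'\|$.
\end{lem}

\begin{proof}
Holomorphic forms are closed, so the right side of (\ref{norm})
depends only on the class of $\theta$, and does so continuously. We
may therefore replace $\theta$ by a K\"ahler form on $X$. Assume that
$\varphi=\beta\wedge\beta'\neq0$, and let $m$ be the probability
measure proportional to $i^{n^2}\varphi\wedge\bar\varphi$. By Yau's
theorem \cite{Y}, for $0<t<1$ the class of $\theta$ contains a
K\"ahler form whose normalized volume is $\mu_t=(1-t)m+t\mu$. In this
metric $|\varphi|^2\mu_t=\|\varphi\|^2m$, so
$|\varphi|^2\leq\|\varphi\|^2/(1-t)$. Since the degrees are
complementary, we also have $|\varphi|\leq|\beta||\beta'|$. Hence
$$\|\varphi\|^2\leq\frac{\|\varphi\|}{\sqrt{1-t}}\int|\beta||\beta'|\,d\mu_t
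\leq\frac{\|\varphi\|\,\|\beta\|\,\|\beta'\|}{\sqrt{1-t}}.$$
Now let $t\to0$.
\end{proof}

For $x\in U$, let $K_x\subset V$ be the space of forms vanishing at
$x$, and let $e_1,\dots,e_n$ be any orthonormal basis of
$P_x=K_x^\perp$. These are global forms, whose values at $x$ are a
unitary coframe. Write $e_S=\bigwedge_{a\in S}e_a$ and
$T_x=\sum ie_a\wedge\bar e_a$, and define
$$\tau_k(x)=\sum_{|S|=k}\|e_S\|^2=\binom nk
\frac{\int T_x^k\theta^{n-k}}{\int\theta^n}.$$
The integrals here are positive, and log-concave in $k$ by
(\ref{af}). Therefore
\begin{equation}\label{kt}
\tau_k\leq\binom nk(\tau_1/n)^k.
\end{equation}
The \emph{Bergman function} of a subspace $H\subset H^{k,0}(X)$ is
$b_H(x)=\sum|\beta_a(x)|^2$, where the $\beta_a$ are an orthonormal
basis of $H$ for (\ref{norm}). Thus $\int b_H\,d\mu=\dim H$. We write
$b_k$ when $H=H^{k,0}(X)$.

\begin{prop}\label{bergman}
Suppose that $H$ contains the image of $\bigwedge^kV$. For $x\in U$,
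$$b_H(x)\geq\sum_{|S|=k}\|e_S\|^{-2},\qquad
b_{n-k}(x)\leq\tau_k(x)\,b_n(x).$$
\end{prop}

\begin{proof}
The number $b_H(x)$ is the sum over $S$ of the squared norms of the
functionals which send $\beta\in H$ to the coefficient of $e_S(x)$ in
$\beta(x)$. Testing on $\beta=e_S$ gives the first inequality.
Likewise, $b_{n-k}(x)$ is the sum over $|S|=k$ of the squared norms
of the functionals $\beta\mapsto(e_S\wedge\beta)(x)$. By Lemma
\ref{yau},
$$|(e_S\wedge\beta)(x)|^2\leq b_n(x)\|e_S\wedge\beta\|^2\leq
b_n(x)\|e_S\|^2\|\beta\|^2,$$
which gives the second inequality.
\end{proof}

It remains to choose the inner product.

\begin{prop}\label{family}
There are inner products on $V$, indexed by $\ep>0$, and a dense
Zariski open set $U_0\subset U$, such that as $\ep\to0$:
\begin{enumerate}
\item The forms $\mu$ converge uniformly on $X$.
\item $\limsup\,\sup_U\tau_k\leq\binom nk g_n^{-k}$.
\item For each $x\in U_0$ and suitable orthonormal bases of $P_x$,
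$$\limsup\tau_k(x)\leq\sigma_k(g_1^{-1},\dots,g_n^{-1}),\qquad
\liminf\sum_{|S|=k}\|e_S\|^{-2}\geq\sigma_k(g).$$
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: balancing.} Write $V_j=V_{j-1}\oplus W_j$, so that
$\dim W_j=n_j\gamma_j$. Inner products on the $W_j$ define forms
$\theta_j$ as above, and a positive number
$\Phi=\int\prod_j\theta_j^{n_j}$. We claim that they can be chosen so
that every unit vector $e\in W_j$ satisfies
\begin{equation}\label{bal}
n_j\int ie\wedge\bar e\wedge\theta_j^{n_j-1}\prod_{l\neq
j}\theta_l^{n_l}=\frac{\Phi}{\gamma_j}.
\end{equation}
Fix reference inner products, and consider those with the same
determinant on each $W_j$. For these we can write
$$\theta_j=\sum_a\exp(\lambda_{j,a})\,iu_{j,a}\wedge\bar u_{j,a},\qquad
\lambda_{j,1}\geq\lambda_{j,2}\geq\cdots,\qquad\sum_a\lambda_{j,a}=0,$$
with $(u_{j,a})_a$ orthonormal for the reference product. Then
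\begin{equation}\label{expand}
\Phi=\prod_jn_j!\cdot\sum_{S}\exp\Bigl(\sum_j\sum_{a\in
S_j}\lambda_{j,a}\Bigr)\int i^{n^2}u_S\wedge\bar u_S,
\end{equation}
where $S=(S_1,\dots,S_s)$, $|S_j|=n_j$, and $u_S$ is the product of
the $u_{j,a}$ with $a\in S_j$.

Consider a sequence along which $\lambda\to\infty$. After passing to
a subsequence, the bases converge. For the limiting bases, let $S_j$
consist of those $a$ for which adding $u_{j,a}$ increases the rank of
$V_{j-1}+\langle u_{j,1},\dots,u_{j,a-1}\rangle$. The limit of $u_S$
is then nonzero. By (\ref{stable}), the numbers
$m_{j,a}=|S_j\cap[1,a]|$ exceed $a/\gamma_j$ for $0<a<\dim W_j$.
Summation by parts gives
$$\sum_j\sum_{a\in S_j}\lambda_{j,a}=\sum_j\sum_{a<\dim W_j}
(\lambda_{j,a}-\lambda_{j,a+1})\Bigl(m_{j,a}-\frac a{\gamma_j}\Bigr)
\longrightarrow\infty.$$
So $\Phi$ is proper by (\ref{expand}), and attains its minimum. At a
minimum its derivatives in trace-free directions vanish, which means
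that the left side of (\ref{bal}) does not depend on $e$. Its sum
over an orthonormal basis is $n_j\Phi$, and the claim follows.

\medskip
\emph{Step 2: rescaling.} Give $V=\bigoplus W_j$ the orthogonal sum
of these inner products. Transport it by the map $D_\ep$ which
multiplies $W_j$ by $\ep^j$. This is the required family, and for it
$\theta=\sum\ep^{2j}\theta_j$.

A product of $n$ one-forms, with $m_j$ factors from $W_j$, vanishes
unless $m_1+\dots+m_j\leq n_1+\dots+n_j$ for all $j$. In that case
$\sum jm_j\geq\sum jn_j$, with equality only if $(m_j)$ equals
$\bn=(n_j)$. So the leading terms in (\ref{norm}) are those whose
holomorphic and antiholomorphic factors both have multidegree $\bn$.
It follows that $\mu\to\prod\theta_j^{n_j}/\Phi$, which is (1). It
also follows that, for $w\in\bigwedge^kV$ with components $w_\bk$ in
$\bigotimes_j\bigwedge^{k_j}W_j$,
\begin{equation}\label{limit}
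\|D_\ep w\|^2\longrightarrow\frac1\Phi\sum_{\bk\leq\bn}\
\prod_j\frac{n_j!}{(n_j-k_j)!}\cdot\int i^{k^2}w_\bk\wedge\bar
w_\bk\wedge\prod_j\theta_j^{n_j-k_j}.
\end{equation}
This is a convergence of hermitian forms, so it is locally uniform
in $w$. For $k=1$ the limit is $\sum|w_j|^2/\gamma_j$, by
(\ref{bal}). Hence $\limsup\sup_U\tau_1\leq n/g_n$, and (2) follows
from (\ref{kt}).

Let $U_0$ be the set where $\dim V_j(x)=r(V_j)$ for all $j$, and fix
$x\in U_0$. The subspace $D_\ep^{-1}K_x$ converges to the associated
graded space
$$\bigoplus_jK_{j,x},\qquad K_{j,x}=\{w\in W_j: w(x)\in V_{j-1}(x)\}.$$
We can therefore choose the bases $e_a$ so that the $D_\ep^{-1}e_a$
converge to a union of orthonormal bases of the $n_j$-dimensional
spaces $K_{j,x}^\perp\subset W_j$. Let $T_j$ be the sum of the forms
$ie\wedge\bar e$ over the $j$-th of these bases, and put
$$I(\bk)=\int\prod_jT_j^{k_j}\theta_j^{n_j-k_j}.$$
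This is positive, since at $x$ the integrand equals
$\prod\theta_j^{n_j}$. There are $N_\bk=\prod\binom{n_j}{k_j}$
subsets $S$ of type $\bk$, that is, with $k_j$ indices in the $j$-th
basis. By (\ref{limit}),
\begin{equation}\label{type}
\sum_{S\text{ of type }\bk}\|e_S\|^2\longrightarrow N_\bk\,I(\bk)/I(0).
\end{equation}

\medskip
\emph{Step 3: the estimate.} We show that
\begin{equation}\label{est}
I(\bk)/I(0)\leq\prod_j\gamma_j^{-k_j}.
\end{equation}
Let $\delta_j$ be the $j$-th unit vector. By (\ref{bal}),
$I(\delta_j)/I(0)=1/\gamma_j$. So it is enough to show that
$I(\bk+\delta_j)/I(\bk)$ is nonincreasing in each coordinate of
$\bk$. For the coordinate $k_j$ this is (\ref{af}). For the others it
follows from the identity
\begin{equation}\label{mod}
I(\bk)\,I(\bk+\delta_l+\delta_j)=I(\bk+\delta_l)\,I(\bk+\delta_j),
\qquad l<j.
\end{equation}
To prove it, remove one factor $\theta_l$ and one factor $\theta_j$
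from the integrand of $I(\bk)$, and use the resulting form $\Psi$ to
define $B$. As $\Psi$ has $r(V_l)-1$ factors built from $V_l$, the
pairing $B$ vanishes on the span of $T_l$ and $\theta_l$. Thus
$a=B(\theta_l,\theta_j)T_l-B(T_l,\theta_j)\theta_l$ is isotropic, and
it is orthogonal to $\theta_l+\theta_j$, whose square is positive. By
(\ref{rad}) we get $B(a,T_j)=0$, which is (\ref{mod}).

Summing (\ref{type}) over $|\bk|=k$ and using (\ref{est}), we obtain
the first half of (3). By the Cauchy--Schwarz inequality, the sum of
the $\|e_S\|^{-2}$ over the $S$ of type $\bk$ has lower limit at
least $N_\bk\prod\gamma_j^{k_j}$. Summing over $\bk$ gives the second
half.
\end{proof}

We can now prove our principal result. Put
$$\Delta_k=h^{k,0}(X)-\sigma_k(g_1,\dots,g_n).$$

\begin{thm}\label{main}
Let $X$ be a compact K\"ahler $n$-fold, and let $V\subset H^{1,0}(X)$
have rank $n$ and slopes $g_1\geq\dots\geq g_n$. For $0\leq k\leq n$,
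the image of $\bigwedge^kV\to H^{k,0}(X)$ has dimension at least
$\sigma_k(g)$, and
\begin{equation}\label{excess}
0\leq\Delta_{n-k}\leq\binom nk g_n^{-k}\,\Delta_n.
\end{equation}
\end{thm}

\begin{proof}
Use the inner products of Proposition \ref{family}. If $H$ is the
image of $\bigwedge^kV$, then Proposition \ref{bergman} gives
$\liminf b_H\geq\sigma_k(g)$ on $U_0$. Since the densities of the
probability measures $\mu$ converge uniformly, Fatou's lemma yields
$\dim H\geq\sigma_k(g)$.

Next fix $c>\binom nkg_n^{-k}$. By Proposition \ref{bergman},
$$c\,h^{n,0}-h^{n-k,0}\geq\int(c-\tau_k)\,b_n\,d\mu.$$
For small $\ep$ the integrand is nonnegative on all of $U$. On $U_0$
its lower limit is at least
$$\bigl(c-\sigma_k(g_1^{-1},\dots,g_n^{-1})\bigr)\sigma_n(g)
=c\,\sigma_n(g)-\sigma_{n-k}(g).$$
Fatou's lemma gives $c\Delta_n\geq\Delta_{n-k}$, and we let $c$
decrease to $\binom nkg_n^{-k}$.
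\end{proof}

By Serre duality and Hodge symmetry,
$\chi(\omega_X)-\prod(g_i-1)=\sum_k(-1)^k\Delta_{n-k}$. The sum of
the numbers $\binom nkg_n^{-k}$ over odd $k$ is at most
$\sinh(n/g_n)$, and $\sinh(7/8)<1$. So (\ref{excess}) yields:

\begin{cor}\label{chi} In the above notation,
\begin{equation}\label{chieq}
\chi(\omega_X)\geq\prod_i(g_i-1)+\bigl(1-\sinh(n/g_n)\bigr)
\Bigl(p_g(X)-\prod_ig_i\Bigr).
\end{equation}
If $g_n\geq8n/7$, then $\chi(\omega_X)\geq\prod(g_i-1)$, with
equality if and only if $p_g(X)=\prod g_i$.
\end{cor}

Taking $V=H^{1,0}(X)$ and using Corollary \ref{geom}, we obtain a
numerical criterion for the existence of fibrations:

\begin{cor}
Let $X$ have maximal Albanese dimension and irregularity $q$. Suppose
that $h^{k,0}(X)<\binom nk(q/n)^k$ for some $k$, or that
$q\geq8n^2/7$ and $\chi(\omega_X)<(q/n-1)^n$. Then a blow-up of $X$
fibers over a projective manifold $Y$ with $0<\dim Y<n$ and
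$q(Y)/\dim Y>q/n$.
\end{cor}

\section{Products of curves}

A product of curves of genera $g_i\geq1$ has slopes $g_i$, and all
its numbers $\Delta_k$ vanish. Conversely, we have:

\begin{thm}\label{equality}
In the situation of Theorem \ref{main}, assume that $g_n>1$ and
$p_g(X)=g_1\cdots g_n$. Then the $g_i$ are integers, and $X$ is
bimeromorphic to a product of curves of genera $g_1,\dots,g_n$.
\end{thm}

\begin{proof}
The case $n=1$ is clear. We first show that the case $s=1$, $n\geq2$
cannot occur, and then argue by induction on $n$. Call a subspace of
$V$ \emph{special} if it is the annihilator of a subgroup of
$H_1(X;\Z)$. There are only countably many special subspaces. For any
map $F\to X$ from a compact K\"ahler manifold, the kernel of $V\to
H^{1,0}(F)$ is special.

\medskip
\emph{Step 1.} Assume that $s=1$ and $n\geq2$, and put $\gamma=q/n$.
Use an inner product satisfying (\ref{bal}), so that
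$\|e\|^2=1/\gamma$ for every unit vector $e\in V$. Then
$b_n\geq1/\tau_n\geq\gamma^n$ on $U$, and the hypothesis forces
$\tau_n=\gamma^{-n}$. By log-concavity,
$\int T_x^k\theta^{n-k}=\gamma^{-k}\int\theta^n$ for all $k$. So, by
(\ref{rad}), $T_x-\theta/\gamma$ lies in the radical of
$B(a,b)=\int ab\,\theta^{n-2}$.

For $M\in{\rm End}(V)$ put $\eta(M)=\sum
iM\alpha_a\wedge\bar\alpha_a$. Let $\mathcal N$ be the complex
subspace of those $M$ for which $\eta(M)$ lies in the complexified
radical. When $K_x\cap P_y=0$, let $\Pi(x,y)$ be the projection onto
$P_y$ along $K_x$. It is holomorphic in $x$ and antiholomorphic in
$y$, its domain is connected, and $\eta(\Pi(x,x))=T_x$. A function of
this kind is determined by its values on the diagonal. Therefore
\begin{equation}\label{polar}
\Pi(x,y)-\gamma^{-1}{\rm id}\in\mathcal N
\end{equation}
wherever $\Pi$ is defined.

\medskip
\emph{Step 2.} We claim that for almost every $y\in U$ there is an
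$x\in U$ with $\dim(K_x\cap P_y)=1$.

Let $\varphi_y\in H^{n,0}(X)$ be the product of a basis of $P_y$. It
vanishes at $x\in U$ exactly when $K_x\cap P_y\neq0$. The lines
$\bigwedge^nP_y$ span the orthogonal complement of the kernel of
$\bigwedge^nV\to H^{n,0}(X)$. So the $\varphi_y$ span the image,
whose dimension is $\gamma^n>1$. By analyticity, a given divisor
equals ${\rm div}\,\varphi_y$ only for a null set of $y$. As only
countably many divisors are supported in $X\setminus U$, for almost
every $y$ the divisor of $\varphi_y$ has a component $D$ meeting $U$.
Moreover, a given $D$ occurs only for a null set of $y$: if $x\in
D\cap U$, then the analytic condition $\varphi_y(x)=0$ fails at
$y=x$.

Suppose that $\dim(K_x\cap P_y)\geq2$ all along $D\cap U$. The
pullback of $P_y$ to a resolution $\tilde D$ then has rank at most
$n-2$. Apply Lemma \ref{cdf} to it. Let $d$ be the dimension of the
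base, and let $V'\subset V$ be the special subspace of forms
vanishing on the general fiber. Then $\dim(V'\cap P_y)\geq d+2$, and
evaluation at $y$ shows that $r(V')\geq d+2$. On the other hand $V'$
has rank at most $d$ on $\tilde D$, so $\dim V'(x)\leq d+1$ along
$D$. Thus $D$ is a component of the locus where a special subspace
drops rank. There are only countably many such $D$, and the claim
follows.

\medskip
\emph{Step 3.} Take $x$ and $y$ as in Step 2. Trivialize $T^*X$ near
$x$, and let $A(x')$ be the matrix of the evaluation map
${\rm ev}_{x'}$ restricted to $P_y$. Then
$\Pi(x',y)=A(x')^{-1}{\rm ev}_{x'}$. Multiply (\ref{polar}) by $\det
A(x')$ and let $x'\to x$. We obtain
$$M={\rm adj}\,A(x)\circ{\rm ev}_x\in\mathcal N.$$
This operator has rank one, has image in $P_y$, and vanishes on
$P_y$. So $\eta(M)=iu\wedge\bar w$, with nonzero $u\in P_y$ and
$w\perp P_y$. Pairing with $iw\wedge\bar u$ gives $\|u\wedge w\|=0$.
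By Lemma \ref{cdf}, $u$ and $w$ come from a curve, and hence lie in a
special subspace $V''$ of rank one.

For some such $V''$ we thus have $V''\cap P_y\neq0$ on a set of
positive measure, and so, by analyticity, for all $y\in U$. The
orthogonal projection $V''\to P_y$ then has rank one and norm one.
Hence $\sum|v_a(y)|^2=1$ for an orthonormal basis $(v_a)$ of $V''$.
Integrating against $\mu$ gives $\dim V''=\gamma$, which contradicts
(\ref{stable}).

\medskip
\emph{Step 4.} Now let $s>1$. Apply Lemma \ref{cdf} to $V$, with base
of dimension $d$, and let $V'$ be the kernel of restriction to the
fiber. Then $r(V')\leq d$, so (\ref{max}) with $c=g_n$ gives
$g_n(n-d)\leq\dim V/V'\leq n-d$. Hence $d=n$. Being Moishezon and
K\"ahler, $X$ is projective.

Next apply Lemma \ref{cdf} to $V_1$. After blowing up we get $f:X\to
Y$, and we again write $d=\dim Y$ and $V'=V\cap f^*H^{1,0}(Y)$. Then
$$g_1n_1-(n_1-d)\leq\dim(V'\cap V_1)\leq\dim V'\leq g_1d.$$
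Since $d\leq n_1$ and $g_1>1$, we have $d=n_1$ and $V'=V_1$. A
holomorphic form on $X$ which vanishes on one smooth fiber vanishes
on all of them, as this is a cohomological condition. So on every
smooth fiber $F$, the rank of $W/V_1$ is $r(W)-n_1$ for $V_1\subset
W\subset V$, and the slopes of $V/V_1$ are $g_{n_1+1},\dots,g_n$.

Choose $\beta_1,\dots,\beta_h\in\bigwedge^{n-n_1}V$ restricting to a
basis of the image of this space in $H^0(F,\omega_F)$. Multiplication
by them embeds $H^0(Y,\omega_Y)^{\oplus h}$ in $H^0(X,\omega_X)$.
Theorem \ref{main} for $Y$ and $F$, together with the hypothesis, now
gives $p_g(Y)=g_1^{n_1}$ and $h=\prod_{i>n_1}g_i$. By Steps 1--3,
$n_1=1$, so $Y$ is a curve of genus $g_1$.

The $\beta_a$ define a map $\omega_Y^{\oplus h}\to f_*\omega_X$. It
is split by integration along the fibers against the $\bar\beta_a$,
because this integration produces $\bar\partial$-closed
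$(1,0)$-currents on $Y$, and the composite is a constant invertible
matrix. So $f_*\omega_{X/Y}=\mathcal O_Y^{\oplus h}\oplus E$, and
$\deg E\geq0$ by Fujita's theorem \cite{Fu}. By Riemann--Roch,
$p_g(X)\geq hg_1+(g_1-1)\,{\rm rk}\,E$. Hence $E=0$ and $p_g(F)=h$.
By induction, every smooth fiber is birational to a product of curves
of genera $g_2,\dots,g_n$. In particular $H^{1,0}(F)=V/V_1$, so
${\rm Alb}(F)\to{\rm Alb}(X)$ has finite kernel.

A product of curves of genus at least two is preserved by no nonzero
translation of its Albanese variety. It follows that the Albanese map
$a$ of $X$ sends each smooth fiber $F_t$ birationally onto a
subvariety with trivial stabilizer. By Torelli's theorem, and the
countability of abelian subvarieties, isogenies and polarizations,
the $a(F_t)$ form countably many translation classes. Each class is
taken on a constructible subset of $Y$. So, for all but finitely many
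$t$, we have $a(F_t)=Z+p(t)$, with $Z$ fixed and $p(t)$ unique. The
map $x\mapsto\bigl(f(x),a(x)-p(f(x))\bigr)$ is then birational from
$X$ to $Y\times Z$.
\end{proof}

\section{Intersection homology and topological Euler characteristics}

Let $Z$ be an irreducible projective variety of dimension $n$, with a
finite morphism $a:Z\to A$ to an abelian variety. Let $\pi:X\to Z$ be
a projective resolution. The slopes of $a$ are by definition those of
$\pi^*a^*H^{1,0}(A)$. As in \cite{CMS}, we put
$I\chi(Z)=\sum(-1)^k\dim IH^k(Z)$.

\begin{prop}\label{ih}
If the slopes of $a$ satisfy $g_n\geq8n/7$, then
$$(-1)^nI\chi(Z)\geq2\prod_i(g_i-1).$$
If $Z$ is a local complete intersection, the same bound holds for
$(-1)^n\chi(Z)$.
\end{prop}

\begin{proof}
By the generic vanishing theorems of \cite{KW} and \cite{GL}, and the
density of torsion characters, there is a rank one local system $L$
of finite order on $A$ such that $IH^k(Z;L)=0$ for $k\neq n$, and
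$H^k(X,\omega_X\otimes L^{\pm1})=0$ for $k>0$. Thus
$(-1)^nI\chi(Z)=\dim IH^n(Z;L)$, and the Hodge components of
$H^n(X;L)$ of types $(n,0)$ and $(0,n)$ both have dimension
$\chi(\omega_X)$.

By the decomposition theorem \cite{BBD}, $IH^n(Z;L)$ has a complement
in $H^n(X;L)$ which restricts to zero on a dense Zariski open set.
The kernel of such a restriction has no component of type $(n,0)$ or
$(0,n)$; this is \cite[8.2.8]{De}, applied on the cyclic cover which
trivializes $L$. Hence $\dim IH^n(Z;L)\geq2\chi(\omega_X)$, and
Corollary \ref{chi} applies.

On a local complete intersection, $\C_Z[n]$ is perverse and has the
intersection complex as a quotient. Perverse sheaves on $A$ have
nonnegative Euler characteristic \cite{FK}, so
$(-1)^n\chi(Z)\geq(-1)^nI\chi(Z)$.
\end{proof}

If $A$ is simple of dimension $q$, all slopes equal $q/n$ and we
obtain (\ref{i3}). The exponent is optimal: for $2n<q$, the $n$-th
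symmetric product of a very general curve of genus $q$ embeds in its
simple Jacobian, and has Euler characteristic
$(-1)^n\binom{2q-2}{n}$.

In the smooth case the Euler characteristic controls the canonical
volume as well. This comes from combining an identity of Libgober and
Wood with a theorem of Ross and Toma.

\begin{prop}
Let $X$ be a compact K\"ahler $n$-fold with $\chi(X)\neq0$, which
either immerses holomorphically in a complex torus or has a K\"ahler
metric of nonpositive sectional curvature. Then
$$K_X^n\leq\Bigl(\frac{n(3n-1)}2\Bigr)^{n-1}|\chi(X)|.$$
For given $n$ and $\chi(X)$, such manifolds form finitely many
deformation types.
\end{prop}

\begin{proof}
In both cases $\Omega^1_X$ is nef, and a K\"ahler form has a
primitive of linear growth on the universal cover. By \cite{CX,JZ}
and Atiyah's $L^2$-index theorem, the numbers
$h_p=(-1)^{n-p}\chi(\Omega_X^p)$ are nonnegative. Put
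$a_i=\int c_i(\Omega^1_X)K_X^{n-i}$, so that $\sum h_p=a_n=|\chi(X)|$.
The Libgober--Wood identity \cite{LW} reads
$$\sum_p\Bigl(p-\frac n2\Bigr)^2h_p=\frac n{12}\,a_n+\frac16\,a_{n-1}.$$
The left side is at most $n^2a_n/4$, so
$a_{n-1}\leq\frac12n(3n-1)\,a_n$. By Schur positivity \cite{DPS},
$a_i\geq a_n>0$ for all $i$. In particular $K_X$ is big and $X$ is
projective. The sequence $(a_i)$ is log-concave: this is proved in
\cite{RT} for ample bundles and classes, and passes to nef ones in
the limit. So $a_{i-1}/a_i\leq a_{n-1}/a_n$ for all $i$, which gives
the bound for $a_1=K_X^n$. Finally, $X$ contains no rational curves,
so $K_X$ is ample, and finiteness follows from \cite{KM}.
\end{proof}

\end{document}
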